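\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Rk}{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\dt{\delta}
\def\vt{\vartheta}
\def\E{\mathcal E}
\def\M{\mathcal M}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\re}{Re}

\title[Unbounded energy growth on a vibrating support]{Unbounded Energy Growth for the Heavy Top and the Double Pendulum on a Vibrating Support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A simple pendulum whose support vibrates vertically, smoothly and periodically has bounded energy along every solution. We show that this fails for the asymmetric heavy top and for the double pendulum. For every nonconstant periodic or quasi-periodic vertical vibration, of any amplitude, there is a motion whose energy grows like $t/\log t$. No motion gains energy faster than linearly. The result covers every top with three distinct moments of inertia outside the Hess case. It covers every double pendulum whose lower rod is no longer than the upper one, and almost every other double pendulum. The kinetic energy of these systems is integrable, so Mather's acceleration theorem does not apply to them. The proof uses neither a genericity assumption on the forcing nor a computer.
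\end{abstract}
\maketitle

\section{Introduction}

This paper concerns two classical mechanical systems, the heavy rigid body with a fixed point and the planar double pendulum. The point of support moves vertically, with height $\xi(t)$. In the frame of the support, gravity $g$ is replaced by $a(t)=g+\ddot\xi(t)$, and the energy is
\begin{equation}\label{eq:H0}
H=K+a(t)V,
\end{equation}
where $K$ is the kinetic energy and $V$ is proportional to the height of the center of mass. We ask whether a bounded vibration can supply an unbounded amount of energy.

For the simple pendulum with smooth periodic $\xi$ the answer is no. Invariant curves at arbitrarily large velocities confine every solution \cite{Le,Yo}. With two degrees of freedom KAM tori no longer confine the motion, and Arnold diffusion \cite{Ar} becomes possible. Mather discovered that for a generic metric on $\T^2$ and a generic time-periodic potential there are orbits of unbounded energy. This theorem was extended in \cite{BT,DLS,Pi,GT,GL}, with linear rates of growth in the last three papers. In these results the flow of $K$ is assumed to be chaotic, typically through a hyperbolic closed orbit with a transverse homoclinic orbit. For the top and the double pendulum the flow of $K$ is integrable, and the potential is not ours to choose. To our knowledge, the existence of motions with unbounded energy was open for both systems.

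Let $b_1\le b_2\le b_3$ be the reciprocals of the principal moments of inertia of the top at the point of support. Let $r=(r_1,r_2,r_3)$ be its center of mass in the principal axes. The \emph{Hess conditions} are
\begin{equation}\label{eq:hess}
r_2=0,\qquad (b_3-b_2)r_1^2=(b_2-b_1)r_3^2 .
\end{equation}
They include the case $r=0$, in which gravity has no effect. The double pendulum has point masses $m_1,m_2>0$ and massless rods of lengths $l_1,l_2>0$. The rod $l_1$ is attached to the support.

Our main result is the following.

\begin{Thm}\label{Thm:main}
Let $\xi$ be any nonconstant periodic or quasi-periodic function of class $C^4$. Consider one of the following systems:
\begin{itemize}
\item[(a)] a heavy top with $b_1<b_2<b_3$ that does not satisfy \eqref{eq:hess};
\item[(b)] a double pendulum with arbitrary masses and $l_2\le l_1$;
\item[(c)] a double pendulum with $l_2>l_1$, for which $(m_2/m_1,l_2/l_1)$ lies outside the zero set of a certain real-analytic function on $(0,\infty)^2$. This function is not identically zero and does not depend on $\xi$.
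\end{itemize}
Then there are constants $c,C>0$ and a motion such that
\[
c\,\frac{t}{\log t}\le H(t)\le C\,\frac t{\log t}\qquad\text{for all large }t .
\]
There is also a motion with $\liminf_{t\to\infty}H(t)<\infty$ and $\limsup_{t\to\infty}H(t)=\infty$.
\end{Thm}

Here a quasi-periodic function of class $C^4$ is the restriction of a $C^4$ function on a torus to an orbit of a linear flow.

\begin{Rk}
We comment on the scope of the theorem.
\begin{itemize}
\item If $\xi$ is constant, then $H$ is conserved. So for these systems an unbounded motion exists if and only if the support moves.
\item Since $\dot H=\dot aV$ is bounded, every motion has $H(t)=O(t)$. Our rate is therefore optimal up to the logarithm. We do not prove that the logarithm is necessary.
\item The exceptional set in $(c)$ is closed, nowhere dense and of measure zero, and it may be empty. We make no claim about that set, about Hess tops with $r\neq0$, or about tops with two equal moments of inertia.
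\end{itemize}
\end{Rk}

The accelerating motion looks as follows. For a while the top spins about its middle axis, or the pendulum spins in its folded position. When $a(t)$ enters a chosen interval of increase, the system performs a rapid series of flips along the separatrices of the free motion. Each flip is timed so that it makes a positive contribution to $\int\dot aV\,dt$. The system then returns to the unstable rotation and waits for the next such interval.

Choosing an itinerary according to the phase of a slow forcing is the idea behind Mather's theorem. We use it in the form due to Gelfreich and Turaev \cite{GT} and to de la Llave (see \cite{GL}). The closest earlier work is that of Dettmann, Fain and Turaev \cite{DFT}, on energy growth in a moving billiard close to an ellipse, where the reference system is also integrable. For constant gravity, the splitting of separatrices of the top is due to Kozlov \cite{Ko} and Ziglin \cite{Zi}. That of the double pendulum was studied by Dullin \cite{Du} and by Moauro and Negrini \cite{MN}. We prove what we need about the splitting directly.

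There are general theorems on diffusion in nearly integrable systems, such as \cite{BBB,Tr,KZ,Gu}. They give drift across a fixed compact range of actions, under smallness and nondegeneracy or genericity assumptions. Our problem is degenerate from that point of view. At speed $1/\eps$, gravity is a perturbation of relative size $\eps^2$, but a flip changes the energy only by a relative amount of order $\eps^3$. Moreover, a single orbit has to pass through all scales $\eps\to0$.

Section \ref{s:mech} states a general theorem. Section \ref{s:conf} puts the two systems into the form required by that theorem, and Section \ref{s:cycle} describes their separatrices. In Section \ref{s:near} we study the forced system near a separatrix cycle. In Section \ref{s:apply} we prove the general theorem and check its nondegeneracy condition. An appendix recalls the coordinates used for the top.

\section{The mechanism and the general theorem}\label{s:mech}

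Let $\T=\R/2\pi\Z$, and let $(J,\theta)$ and $(p,\psi)$ be canonical pairs with $J>0$ and $\theta,\psi\in\T$. Put $y=p/J$ and $z=(y,\psi)$. Consider
\begin{equation}\label{eq:H}
H=J^2k(z)+a(t)V(z,\theta),
\end{equation}
where $k$ and $V$ are smooth and $z$ ranges over an open subset of $\R\times\T$. The free motion, with $a=0$ and $J=1$, is the flow of
\[
D=k_y\,\partial_\psi-k_\psi\,\partial_y+(2k-yk_y)\,\partial_\theta .
\]
It projects to the Hamiltonian flow of $k$ on the cylinder. We make the following assumptions.

\begin{itemize}
\item[(A1)] The function $k$ has distinct nondegenerate saddles $z_1,\dots,z_n$, $n\ge1$, on one level $k=k_*>0$. For each $i$ modulo $n$ there is a separatrix $\Gamma_i(s)$ going from $z_i$ to $z_{i+1}$.
\item[(A2)] Each function $V(z_i,\cdot)$ has zero mean.
\end{itemize}

Over a saddle, the angle $\theta$ turns with frequency $\Omega=2k_*$. The free orbits over $\Gamma_i$ are
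\begin{equation}\label{eq:free}
s\mapsto(\Gamma_i(s),\vt+\theta_i(s)),\qquad \theta_i(s)=\int_0^s(2k-yk_y)(\Gamma_i(s'))\,ds' .
\end{equation}
We call $\vt$ the \emph{phase}. The Poincar\'e--Melnikov potential is
\begin{equation}\label{eq:mel}
\Phi_i(\vt)=\int^*V(\Gamma_i(s),\vt+\theta_i(s))\,ds,\qquad
\int^*f\,ds:=\lim_{\eta\downarrow0}\int_\R e^{-\eta|s|}f(s)\,ds .
\end{equation}
Lemma \ref{Lm:G} shows that it exists and is smooth. We assume further:

\begin{itemize}
\item[(A3)] Each $\Phi_i$ has a nondegenerate critical point $\vt_i$, and $\Phi_*:=\sum_i\Phi_i(\vt_i)>0$.
\item[(A4)] The function $a$ is $C^2$, and $a,\dot a,\ddot a$ are bounded. There are $P,\tau,a_0>0$ such that every interval of length $P$ contains a \emph{rising} interval and a \emph{falling} interval. These are closed intervals of length $5\tau$ on which $|a|\ge a_0$ and, respectively, $\dot a\ge a_0$ or $\dot a\le-a_0$.
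\end{itemize}

\begin{Thm}\label{Thm:gen}
Under {\rm(A1)--(A4)}, the system \eqref{eq:H} has a solution with $H(t)\asymp t/\log t$ as $t\to\infty$. It also has a solution with $\liminf H<\infty$ and $\limsup H=\infty$.
\end{Thm}

Here $f\asymp g$ means that $f/g$ lies between two positive constants. The potential $\Phi_i$ enters the proof twice. Its derivative governs the change of $k$ during a flip, and its value governs the change of energy. Put
\begin{equation}\label{eq:F}
F=k_\psi V_y+k_y(yV_\theta-V_\psi)=2kV_\theta-DV .
\end{equation}
The first expression shows that $F(z_i,\theta)=0$ for all $\theta$.

\begin{Lm}\label{Lm:G}
There are smooth functions $G,W$ with $V=DG+W$ and $W(z_i,\cdot)=0$ for all $i$. Along the orbit \eqref{eq:free},
\[
\int_\R W\,ds=\Phi_i(\vt),\qquad \int_\R F\,ds=\Omega\,\Phi_i'(\vt).
\]
\end{Lm}

\begin{proof}
By (A2), we can choose a smooth $G$ which, for $z$ near $z_i$, equals the zero-mean primitive of $V(z_i,\cdot)/\Omega$. Then $W=V-DG$ vanishes over the saddles. So its integral, and the $\vt$-derivatives of that integral, converge exponentially.

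Let $f$ be a $C^1$ function with bounded derivative which is asymptotic, at each end of $\R$, to a periodic function of zero mean. Integration by parts gives
\begin{equation}\label{eq:abel}
\int^*f'\,ds=\lim_{\eta\downarrow0}\eta\int_0^\infty e^{-\eta s}\big(f(s)-f(-s)\big)\,ds=0 .
\end{equation}
This applies to $G$ along \eqref{eq:free}, because $\theta_i(s)-\Omega s$ has limits at $\pm\infty$. The first identity follows.

Since $Dk=0$ and $D$ commutes with $\partial_\theta$, we have $F=2kW_\theta+D(2kG_\theta-V)$. The function $2kG_\theta-V$ vanishes over the saddles. This gives the second identity.
\end{proof}

\section{The configuration of the two systems}\label{s:conf}

Multiplying $a$ by a positive constant does not affect (A4). We use this to normalize the potentials.

\subsection{The heavy top}
Let $M$ be the angular momentum and $\gamma$ the upward unit vector, both written in the principal axes. With $\omega=(b_1M_1,b_2M_2,b_3M_3)$, the Euler--Poisson equations and the energy are
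\[
\dot M=M\times\omega+a(t)\,\gamma\times r,\qquad \dot\gamma=\gamma\times\omega,\qquad
H=\tfrac12M\cdot\omega+a(t)\,r\cdot\gamma .
\]
The quantity $M\cdot\gamma$ is conserved, and we work on its zero level. In the coordinates of Appendix \ref{app}, $H$ has the form \eqref{eq:H} with $J=|M|$ and
\[
k=\tfrac12\big[(1-y^2)(b_1\sin^2\psi+b_2\cos^2\psi)+b_3y^2\big],\qquad V=r\cdot\gamma .
\]
The point $z$ represents the unit vector $\mathbf z=M/J$. Changing $\theta$ rotates $\gamma$ about $\mathbf z$. In particular $V$ is a first harmonic in $\theta$, so (A2) holds.

\subsection{The double pendulum}
Let $\theta$ and $\theta+\psi$ be the angles of the upper and lower rods from the downward vertical. Divide the Lagrangian by $m_2l_1l_2$, and set
\[
A=\frac{(m_1+m_2)l_1}{m_2l_2},\qquad B=\frac{l_2}{l_1}.
\]
The pair $(A,B)$ is an analytic reparametrization of $(m_2/m_1,l_2/l_1)$. It ranges over the connected set $\{A,B>0,\ AB>1\}$. Write
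\[
I=A+B+2\cos\psi,\quad \Delta=AB-\cos^2\psi,\quad I_0=A+B-2,\quad \Delta_0=AB-1 .
\]
All four quantities are positive. After absorbing $1/l_1$ into $a$, we have
\[
K=\tfrac12\big[I\dot\theta^2+2(B+\cos\psi)\dot\theta\dot\psi+B\dot\psi^2\big],\qquad
V=-\re\big[e^{i\theta}(A+e^{i\psi})\big].
\]
The momentum conjugate to $\theta$ is $J=I\dot\theta+(B+\cos\psi)\dot\psi$. For $J>0$ the Hamiltonian has the form \eqref{eq:H}, with
\[
k=\frac1{2I}+\frac I{2\Delta}\Big(y-\frac{B+\cos\psi}{I}\Big)^2 .
\]
Again $V$ is a first harmonic in $\theta$, so (A2) holds.

\section{Separatrix cycles of the free motions}\label{s:cycle}

\subsection{The heteroclinic cycle of the Euler top}\label{ss:top}
Assume $b_1<b_2<b_3$. The saddles of $k$ are $\mathbf z=\pm(0,1,0)$, on the level $k_*=b_2/2$. Choose $\kappa_1,\kappa_3$ with
\[
\kappa_1^2=\frac{b_3-b_2}{b_3-b_1},\qquad \kappa_3^2=\frac{b_2-b_1}{b_3-b_1},
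\]
and put
\[
\mu=(b_3-b_1)\kappa_1\kappa_3,\quad \mathbf v=(\kappa_1,0,\kappa_3),\quad
\mathbf n=(-\kappa_3,0,\kappa_1),\quad \mathbf e=\mathbf v\times\mathbf n=(0,-1,0).
\]
Then
\begin{equation}\label{eq:septop}
\mathbf z(s)=\sech(\mu s)\,\mathbf v+\tanh(\mu s)\,\mathbf e,\qquad
\omega(s)=b_2\,\mathbf z(s)+\mu\sech(\mu s)\,\mathbf n
\end{equation}
solve $\mathbf z'=\mathbf z\times\omega$. Fix $\kappa_1>0$. The two signs of $\kappa_3$ give opposite signs of $\mu$, hence two separatrices running in opposite directions. So (A1) holds with $n=2$.

\subsection{The homoclinic loops of the free double pendulum}\label{ss:dp}
The function $k$ has a saddle at $\psi=\pi$, on the level $k_*=1/(2I_0)$. Since $I-I_0=4\cos^2(\psi/2)$, the free motion on this level satisfies
\[
\psi'=\pm\frac{2\cos(\psi/2)}{\sqrt{I_0\Delta}},\qquad
\theta'=\frac{1-(B+\cos\psi)\psi'}{I},\qquad -\pi<\psi<\pi .
\]
There are two homoclinic loops $\Gamma_\pm$. Either one satisfies (A1) with $n=1$. Let $\psi(s)$ be the increasing solution with $\psi(0)=0$, and define the odd functions
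\begin{equation}\label{eq:phichi}
\varphi(\psi)=\int_0^\psi\frac{\sqrt{I_0\Delta}}{2I\cos(\psi/2)}\,d\psi,\qquad
\chi(\psi)=-\int_0^\psi\frac{B+\cos\psi}{I}\,d\psi .
\end{equation}
On $\Gamma_\pm$ the relative angle is $\pm\psi(s)$, and
\begin{equation}\label{eq:sepdp}
\theta=\vt+\varphi(\psi(s))\pm\chi(\psi(s)),\qquad ds=I\,d\varphi .
\end{equation}

\section{The forced system near a separatrix cycle}\label{s:near}

Throughout this section we assume (A1)--(A4).

\subsection{Rescaled equations and admissible curves}
Put $\rho=\log J$ and $\eps=e^{-\rho}$. Thus $\eps$ is a function on the phase space, and it is small at high energy. With the new time $ds=J\,dt$, Hamilton's equations become
\begin{equation}\label{eq:sys}
\begin{aligned}
\psi'&=k_y+\eps^2aV_y,& y'&=-k_\psi+\eps^2a(yV_\theta-V_\psi),\\
\theta'&=2k-yk_y-\eps^2ayV_y,\qquad& \rho'&=-\eps^2aV_\theta,\qquad t'=\eps .
\end{aligned}
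\end{equation}
All orbits considered stay over a fixed compact neighborhood of the cycle, on which $k\ge k_*/2$. From \eqref{eq:F} and \eqref{eq:sys},
\begin{equation}\label{eq:k}
k'=\eps^2a(t)F .
\end{equation}
Define the corrected energy $\E=H-\eps\dot aG$. Since $H'=\eps\dot aV$, Lemma \ref{Lm:G} gives
\begin{equation}\label{eq:E}
\E'=\eps\dot a(t)W+O(\eps^2).
\end{equation}
For large $J$ we have $\E\asymp H\asymp J^2$.

By the Morse lemma there are coordinates $(u,w)$ near $z_i$ in which $k-k_*=\pm uw$. We choose them so that $\Gamma_{i-1}$ arrives along the positive $w$-axis and $\Gamma_i$ leaves along the positive $u$-axis. Then
\begin{equation}\label{eq:uw}
u'=\Lambda(u,w)u+O(\eps^2),\qquad w'=-\Lambda(u,w)w+O(\eps^2).
\end{equation}
Here $\Lambda$ is smooth, and $\Lambda\ge2\lambda$ near every saddle for some constant $\lambda>0$. The error terms are $O(\eps^2)$ together with their first derivatives in $(u,w,\theta,t,\rho)$.

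Let $\mathcal B_i$ be the box $\{|u|,|w|\le\dt\}$, with $\theta,t,\rho$ unrestricted. Its entry and exit sections are the faces
\[
\Sigma_i^{\rm in}=\{w=\dt\},\qquad \Sigma_i^{\rm out}=\{u=\dt\}.
\]
On $\Sigma_i^{\rm out}$ we define the phase by $\vt=\theta-\theta_i(s_i)$, where $s_i$ is the time at which $\Gamma_i$ leaves the box.

The constants are chosen in the following order. First fix $0<\beta\le1$ so that, on each window $|\vt-\vt_i|\le\beta$,
\begin{equation}\label{eq:window}
\Phi_i''\neq0,\qquad |\Phi_i(\vt)-\Phi_i(\vt_i)|\le\frac{\Phi_*}{4n}.
\end{equation}
Next fix $0<c_0\le1$ so that, for $\vt$ in the window and $t$ in any rising or falling interval,
\begin{equation}\label{eq:c0}
\Omega|a\Phi_i''(\vt)|\ge c_0,\qquad \Omega|a\Phi_i'(\vt_i\pm\beta)|\ge c_0,\qquad \Omega|a\Phi_i'(\vt)|\le1/c_0 .
\end{equation}
Put $L=4/c_0$. Then take $\dt$ small. Finally, work in the region $J\ge J_0$, with $J_0$ large depending on $\dt$. Constants denoted by $C$, or implicit in $O(\cdot)$ and $\asymp$, may depend on $L$ but not on $\dt$ or $J_0$. The symbol $o(1)$ refers to $J_0\to\infty$ with $\dt$ fixed, so such terms can be absorbed into $O(\dt)$.

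\begin{Def}
A compact $C^1$ arc in $\Sigma_i^{\rm in}$, with parameter $\sigma$, is \emph{admissible} if:
\begin{enumerate}
\item $k_\sigma\neq0$ and $|\theta_\sigma|+|t_\sigma|+|\rho_\sigma|\le L\eps^{-2}|k_\sigma|$;
\item each of $t$ and $\rho$ varies by at most $\sqrt\dt$ along the arc;
\item $|k-k_*|\le L\eps^2$ on the arc, while at its two ends $|k-k_*|\ge\eps^2/L$ and $u$ has opposite signs.
\end{enumerate}
\end{Def}

The next two lemmas show that admissible curves reproduce themselves, and that the time spent near a saddle can be chosen.

\begin{Lm}[Passage near a saddle]\label{Lm:pass}
Take an admissible curve in $\Sigma_i^{\rm in}$, and let $\bar\eps$ be the value of $\eps$ at one of its points. Let
\[
\frac3\lambda\log\frac1{\bar\eps}\le T_0\le\frac{2P}{\bar\eps}.
\]
There is a subarc whose orbits stay in $\mathcal B_i$ for an $s$-time in $[T_0,T_0+6\pi/\Omega]$ and leave through $\Sigma_i^{\rm out}$. The exit points form a $C^1$ graph over the window $|\vt-\vt_i|\le\beta$, on which
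\begin{equation}\label{eq:exit}
\eps^{-2}|k-k_*|+\eps^{-2}\Big|\frac{dk}{d\vt}\Big|+\Big|\frac{dt}{d\vt}\Big|+\Big|\frac{d\rho}{d\vt}\Big|\le C\dt .
\end{equation}
During the passage, $\E$ changes by $O(\dt\bar\eps+\bar\eps^{\,2}T_0)$.
\end{Lm}

\begin{Lm}[Flip]\label{Lm:flip}
Take a graph over the window in $\Sigma_i^{\rm out}$ satisfying \eqref{eq:exit}. Assume that its values of $t$ lie in one rising or falling interval. Then the flow carries it along $\Gamma_i$ to an admissible curve in $\Sigma_{i+1}^{\rm in}$, in an $s$-time bounded in terms of $\dt$. During this flight, $\E$ changes by
\begin{equation}\label{eq:gain}
\eps\big(\dot a(t)\Phi_i(\vt)+O(\dt)\big).
\end{equation}
\end{Lm}

\subsection{The passage near a saddle}
The derivative estimate below follows Shilnikov's boundary value method \cite{Sh}. Compare also the exchange lemma \cite{JK}.

\begin{proof}[Proof of Lemma \ref{Lm:pass}]
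Put $T_1=T_0+6\pi/\Omega+1$. Up to time $T_1$, the variable $\rho$ changes by $O(\bar\eps)$ along each orbit in the box. Hence $\eps\asymp\bar\eps$ throughout.

\emph{Step 1: the exit time.} By \eqref{eq:uw}, the flow crosses the faces $w=\pm\dt$ strictly inward and the faces $u=\pm\dt$ strictly outward. At the ends of the curve, $|u|\ge\eps^2/(L\dt)$. For small $\dt$ this implies that $|u|'\ge\lambda|u|$ for as long as the orbit is in the box. So the two end orbits leave through opposite faces, in time at most $\lambda^{-1}\log(L\dt^2/\eps^2)<T_0$.

Parametrize the curve by $\sigma\in[0,1]$, with $u>0$ at $\sigma=0$. Consider the set of $\sigma$ whose orbit leaves through $u=\dt$ at a time $T(\sigma)<T_1$. This set is relatively open, and $T$ is $C^1$ on it. It contains $0$ but not $1$. Let $[0,\sigma_1)$ be its component containing $0$.

We claim that $T(\sigma)\to T_1$ as $\sigma\uparrow\sigma_1$. Otherwise the orbit of $\sigma_1$ would stay in the closed box until it reached $u=\dt$ at a time less than $T_1$. Then $\sigma_1$ would belong to the set, which is impossible. Hence there is a subarc which $T$ maps onto $[T_0,T_0+6\pi/\Omega]$. We restrict to this subarc.

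\emph{Step 2: the orbits.} Integrate the equation for $w$ forward and the equation for $u$ backward. This gives
\[
|w(s)|\le\dt e^{-\lambda s}+C\eps^2,\qquad |u(s)|\le\dt e^{-\lambda(T-s)}+C\eps^2 .
\]
Since $\eps T\le C$ and $e^{-\lambda T}\le\bar\eps^{\,3}$, we obtain
\begin{equation}\label{eq:int}
\int_0^T(|u|+|w|)\,ds\le C\dt,\qquad |k(T)-k_*|=\dt|w(T)|\le C\dt\eps^2 .
\end{equation}
We have $|W|\le C(|u|+|w|)$ in the box. So the assertion about $\E$ follows from \eqref{eq:E}.

\emph{Step 3: the derivatives.} A subscript $\sigma$ now denotes differentiation at fixed $s$. Put
\[
Z(s)=|u_\sigma|+|w_\sigma|,\qquad N(s)=|\theta_\sigma|+|t_\sigma|+|\rho_\sigma|,\qquad \bar N=\max_{[0,T]}N .
\]
With $\Lambda_0=\Lambda(0,0)\ge2\lambda$, the variational equations give
\begin{gather}
|u_\sigma'-\Lambda_0u_\sigma|+|w_\sigma'+\Lambda_0w_\sigma|\le C\dt Z+C\eps^2N,\label{eq:var1}\\
|\theta_\sigma'|+|t_\sigma'|+|\rho_\sigma'|\le CZ+C\eps N .\label{eq:var2}
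\end{gather}
The boundary conditions are $w_\sigma(0)=0$ and $u_\sigma(T)=-u'(T)T_\sigma=O(\dt|T_\sigma|)$. Apply Duhamel's formula forward to $w_\sigma$ and backward to $u_\sigma$:
\[
Z(s)\le C\dt|T_\sigma|e^{-2\lambda(T-s)}+C\eps^2\bar N+C\dt\int_0^Te^{-2\lambda|s-s'|}Z(s')\,ds' .
\]
The integral operator maps each of the functions $1$ and $e^{-\lambda(T-s)}$ to a function bounded by $C\dt$ times itself. Iterating the inequality, for small $\dt$, we find
\begin{equation}\label{eq:Z}
Z(s)\le C\big(\dt|T_\sigma|e^{-\lambda(T-s)}+\eps^2\bar N\big),\qquad
\int_0^TZ\,ds\le C\big(\dt|T_\sigma|+\eps\bar N\big).
\end{equation}
Gronwall's inequality in \eqref{eq:var2} gives $\bar N\le C\big(N(0)+\int_0^TZ\,ds\big)$, because $\eps T\le C$. Therefore
\[
\bar N\le C\big(N(0)+\dt|T_\sigma|\big).
\]
On the entry section, $|k_\sigma(0)|=\dt|u_\sigma(0)|$. Admissibility and \eqref{eq:Z} yield
\[
N(0)\le L\eps^{-2}|k_\sigma(0)|\le C\dt\big(\dt|T_\sigma|+\bar N\big).
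\]
For small $\dt$, the last two inequalities imply
\begin{equation}\label{eq:N}
\bar N\le C\dt|T_\sigma|,\qquad |k_\sigma(0)|\le C\dt\eps^2|T_\sigma| .
\end{equation}
In particular $T_\sigma\neq0$, since $k_\sigma(0)\neq0$.

In the box, $|F|+|F_\theta|\le C(|u|+|w|)$. Differentiating \eqref{eq:k} therefore gives
\[
|k_\sigma'|\le C\eps^2\big(Z+(|u|+|w|)N\big).
\]
By \eqref{eq:int}, \eqref{eq:Z} and \eqref{eq:N}, it follows that $|k_\sigma(T)|\le C\dt\eps^2|T_\sigma|$.

\emph{Step 4: the exit curve.} Its tangent vector is the variation at fixed time plus $T_\sigma$ times the vector field. At the exit point,
\[
\theta'=\Omega+O(\dt),\qquad k'=O(\dt\eps^2),\qquad |t'|+|\rho'|=O(\eps).
\]
So along the exit curve
\[
\frac{d\theta}{d\sigma}=(\Omega+O(\dt))T_\sigma,\qquad
\eps^{-2}\Big|\frac{dk}{d\sigma}\Big|+\Big|\frac{dt}{d\sigma}\Big|+\Big|\frac{d\rho}{d\sigma}\Big|\le C\dt|T_\sigma| .
\]
The phase is thus strictly monotone. It covers an interval of length at least $5\pi>2\pi+2\beta$. Restricting to one copy of the window modulo $2\pi$ completes the proof.
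\end{proof}

\subsection{The flight along a separatrix}

\begin{proof}[Proof of Lemma \ref{Lm:flip}]
Consider the compact arc of $\Gamma_i$ between the two sections. Near it, use coordinates $(x,k)$ on the cylinder, where $x$ is the free time elapsed since $u=\dt$. Replace $k$ by $h=\eps^{-2}(k-k_*)$. By \eqref{eq:k}, we have $h'=aF+2h\rho'$.

Let $\eps\to0$ with $h$ bounded. In the variables $(x,h,\theta,t,\rho)$, the vector field \eqref{eq:sys} converges in $C^1$, uniformly in $t$, to
\[
x'=1,\qquad h'=a(t)F,\qquad \theta'=2k-yk_y,\qquad t'=\rho'=0,
\]
where the functions are evaluated over $\Gamma_i(s_i+x)$. The section $\Sigma_{i+1}^{\rm in}$ converges in $C^1$ to a level of $x$. Hence the map between the sections is $o(1)$-close in $C^1$ to
\[
(h,\theta,t,\rho)\mapsto\big(h+a(t)R(\vt),\ \theta+\mathrm{const},\ t,\ \rho\big).
\]
Here $R(\vt)$ is the integral of $F$ along the part of \eqref{eq:free} between the sections. The two omitted tails are $O(\dt)$ in $C^1$. So Lemma \ref{Lm:G} gives $R=\Omega\Phi_i'+O(\dt)$ in $C^1$.

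On the initial graph, $h$ and $dh/d\vt$ are $O(\dt)$ by \eqref{eq:exit}. Parametrize the image by the initial phase $\vt$. On the image we then have
\begin{gather*}
\eps^{-2}(k-k_*)=\Omega a\Phi_i'(\vt)+O(\dt),\qquad
\eps^{-2}\frac{dk}{d\vt}=\Omega a\Phi_i''(\vt)+O(\dt),\\
\frac{d\theta}{d\vt}=1+O(\dt),\qquad \Big|\frac{dt}{d\vt}\Big|+\Big|\frac{d\rho}{d\vt}\Big|=O(\dt).
\end{gather*}
The function $a$ has constant sign on the interval, and $\Phi_i'$ has opposite signs at the ends of the window. For small $\dt$, all three conditions of admissibility now follow from \eqref{eq:c0}.

Finally, the integral of $W$ during the flight is $\Phi_i(\vt)+O(\dt)$, by Lemma \ref{Lm:G} and the same bound on the tails. Together with \eqref{eq:E}, this proves \eqref{eq:gain}.
\end{proof}

\section{Applying the mechanism}\label{s:apply}

\subsection{Construction of the accelerating orbit}

\begin{proof}[Proof of Theorem \ref{Thm:gen}]
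In $\Sigma_1^{\rm in}$, fix $\theta$, $t$ and a value of $J$ much larger than $J_0$. Let $k-k_*$ range over $[-\eps^2,\eps^2]$. This is an admissible curve.

We describe a \emph{round}. It replaces an admissible curve in $\Sigma_1^{\rm in}$ by another one, which is the image of a subarc under the flow.

\emph{Waiting.} Let $\bar t,\bar\eps$ be the values of $t,\eps$ at one point of the curve. Choose a rising interval $[t_0,t_0+5\tau]\subset[\bar t+P,\bar t+2P]$. Apply Lemma \ref{Lm:pass}, with $T_0$ determined by $\bar t+\bar\eps T_0=t_0+\tau$. The entry times are within $\sqrt\dt$ of $\bar t$, and $\eps=\bar\eps(1+O(\sqrt\dt))$ during the passage. For small $\dt$, all exit times therefore lie in $[t_0+\tau/2,\,t_0+3\tau/2]$.

\emph{Flipping.} Now apply Lemmas \ref{Lm:flip} and \ref{Lm:pass} alternately, always with the smallest allowed $T_0$. A complete turn around the cycle consists of $n$ flips and the passages between them. It takes physical time $o(1)$. Stop at the end of the first turn after which some point of the curve has $t\ge t_0+3\tau$. By condition (2) of admissibility, all points of that curve have $t\in[t_0+2\tau,t_0+4\tau]$. So every flip took place in the rising interval, as Lemma \ref{Lm:flip} requires.

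\emph{The gain.} Consider any orbit that survives the round. The round lasts a physical time between $P/2$ and $3P$. Since $|d\rho/dt|\le C\eps$, the value of $\eps$ on this orbit is constant up to a factor $1+o(1)$. The flipping stage lasts between $\tau/2$ and $4\tau$. Each turn after the first takes physical time $\asymp\eps\log(1/\eps)$. So the stage does end, and the number of turns is $\asymp1/(\eps\log(1/\eps))$.

By Lemmas \ref{Lm:pass} and \ref{Lm:flip}, one turn changes $\E$ by
\[
\eps\Big(\dot a(t)\sum_{i=1}^n\Phi_i(\vt^{(i)})+O(\dt)\Big),
\]
where each $\vt^{(i)}$ lies in its window. By \eqref{eq:window} and (A4), this is positive and $\asymp\eps$ when $\dt$ is small. The waiting stage changes $\E$ only by $O(\eps)$. Let $\E_j$ be the corrected energy after $j$ rounds. Since $\E\asymp\eps^{-2}$, we have shown that
\begin{equation}\label{eq:round}
\frac c{\log\E_j}\le\E_{j+1}-\E_j\le\frac C{\log\E_j}.
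\end{equation}

In particular the orbits stay in $J\ge J_0$, so the rounds can be repeated indefinitely. They determine nested compact subarcs of the initial curve. Take a point in their intersection. Along its orbit, \eqref{eq:round} implies
\[
\E_{j+1}\log\E_{j+1}-\E_j\log\E_j\asymp1 .
\]
Hence $\E_j\asymp j/\log j$ for large $j$. The $j$th round ends at a time $\asymp j$, and both $\dot H$ and $H-\E$ are bounded. Therefore $H(t)\asymp t/\log t$.

For the second assertion, use falling intervals as well. A round based on a falling interval decreases $\E$ by an amount $\asymp1/\log\E$. On an admissible curve, $J$ varies by a factor of at most $e^{\sqrt\dt}$, and one round changes $J$ by a factor $1+o(1)$. For $j=1,2,\dots$, perform rising rounds until $J\ge(j+4)J_0$ on the whole curve. Then perform falling rounds until $J\le3J_0$ on the whole curve. Each stage is finite and stays in $J\ge J_0$. The nested subarcs give the required solution.
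\end{proof}

\subsection{Verification of nondegeneracy}
In both systems $V$ is a first harmonic in $\theta$. So on each separatrix
\[
\Phi(\vt)=\pm\re\big(e^{i(\vt+\mathrm{const})}\M\big)
\]
for a complex number $\M$. If $\M\neq0$ on every separatrix of the cycle, then (A3) holds with each $\vt_i$ the maximum point of $\Phi_i$.

\subsubsection{The top}
The following computation recovers the splitting criterion of Kozlov and Ziglin \cite{Ko,Zi}.

\begin{Lm}\label{Lm:top}
If \eqref{eq:hess} fails, then $\M\neq0$ on every separatrix \eqref{eq:septop}.
\end{Lm}

\begin{proof}
Put $\mathbf f=\mathbf z\times\mathbf n=\sech(\mu s)\,\mathbf e-\tanh(\mu s)\,\mathbf v$. From \eqref{eq:septop},
\[
\mathbf n\times\omega=-b_2\mathbf f,\qquad
\mathbf f\times\omega=b_2\mathbf n-\mu\sech(\mu s)\,\mathbf z,\qquad
\mathbf f'=-\mu\sech(\mu s)\,\mathbf z .
\]
Hence $\mathbf c=e^{ib_2s}(\mathbf n+i\mathbf f)$ solves $\mathbf c'=\mathbf c\times\omega$. The unit solutions $\gamma$ orthogonal to $\mathbf z$ are $\re(e^{i\alpha}\mathbf c)$, where $\alpha$ differs from $\vt$ by a constant. So $\M=\int^*r\cdot\mathbf c\,ds$.

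With $q=\pi b_2/(2\mu)$, the standard Fourier transforms are
\begin{gather*}
\int^*e^{ib_2s}\,ds=0,\qquad
\int^*e^{ib_2s}\sech(\mu s)\,ds=\frac\pi{|\mu|\cosh q},\\
\int^*e^{ib_2s}\tanh(\mu s)\,ds=\frac{i\pi}{|\mu|\sinh q}.
\end{gather*}
Thus
\[
\M=\frac\pi{|\mu|}\Big(\frac{\kappa_1r_1+\kappa_3r_3}{\sinh q}-\frac{i\,r_2}{\cosh q}\Big).
\]
If this vanishes, then $r_2=0$ and $\kappa_1^2r_1^2=\kappa_3^2r_3^2$, which is \eqref{eq:hess}.
\end{proof}

\subsubsection{The double pendulum}
Here the phase $\varphi$ is an elliptic integral. We show that the sum of the two coefficients is positive, without evaluating either of them.

Put $f=e^{i\chi}(A+e^{i\psi})$, so that $f(-\psi)=\overline{f(\psi)}$. By \eqref{eq:sepdp}, the coefficients of the two loops are
\[
\M_+=\int^*e^{i\varphi}f\,ds,\qquad \M_-=\int^*e^{i\varphi}\bar f\,ds .
\]
Using $I\chi_\psi=-(B+\cos\psi)$, we compute
\[
(If)_\psi=-e^{i\chi}\big[3\sin\psi\,(A+e^{i\psi})+i\Delta_0\big].
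\]
Therefore
\begin{equation}\label{eq:Q}
Q:=-(I\re f)_\psi=3\sin\psi\,\big[A\cos\chi+\cos(\psi+\chi)\big]-\Delta_0\sin\chi .
\end{equation}
Write $ds=I\,d\varphi$ and integrate by parts. The term $\frac d{ds}(e^{i\varphi}I\re f)$ contributes nothing, by \eqref{eq:abel}. Since $Q$ and $\varphi$ are odd, we obtain
\begin{equation}\label{eq:sum}
\M_++\M_-=4\int_0^\pi Q(\psi)\sin\varphi(\psi)\,d\psi .
\end{equation}

\begin{Lm}\label{Lm:dp}
The function $\M_++\M_-$ is real-analytic on $\{A,B>0,\ AB>1\}$. It is positive when $B\le1$.
\end{Lm}

\begin{proof}
Substitute $\psi=2\gd x$, where $\gd x=\int_0^x\sech$ is the Gudermannian function. Then $\cos(\psi/2)=\sech x$ and $d\psi=2\sech x\,dx$. By \eqref{eq:phichi},
\begin{equation}\label{eq:slope}
\frac{d\varphi}{dx}=\frac{\sqrt{I_0\Delta}}I .
\end{equation}
For complex $(A,B)$ close to a given real point, $Q$ is bounded and $|\operatorname{Im}\varphi|\le x/2$. So the integrand of \eqref{eq:sum}, written in the variable $x$, is holomorphic in $(A,B)$ and is $O(e^{-x/2})$. This proves analyticity.

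Now let $B\le1$, so that $A>1\ge B$.

\emph{Step 1: $Q/\psi^2$ is positive and nonincreasing on $(0,\pi)$.}
Integration in \eqref{eq:phichi} gives $\chi=-\psi/2+\zeta$, where
\[
\zeta=\frac{A-B}2\int_0^\psi\frac{d\psi}I=\nu\arctan\Big(\sqrt{\tfrac{I_0}{I_0+4}}\,\tan\tfrac\psi2\Big),\qquad
\nu=\frac{A-B}{\sqrt{(A+B)^2-4}} .
\]
Since $AB>1$, we have $0<\nu<1$. Hence $\zeta$ is increasing and $0\le\zeta\le\psi/2$. Formula \eqref{eq:Q} becomes
\[
Q=3(A-1)\sin\psi\cos\chi+6\sin\psi\cos\tfrac\psi2\cos\zeta+\Delta_0\sin(-\chi).
\]
All three terms are nonnegative, and the second is positive. We check that each is nonincreasing after division by $\psi^2$.

For the second term, the factors $\sin\psi/\psi^2$, $\cos(\psi/2)$ and $\cos\zeta$ are all positive and decreasing.

For the third term, $\chi''=(A-B)\sin\psi/I^2\ge0$. So $-\chi$ is concave, vanishes at $0$ and takes values in $[0,\pi/2]$. Then $\sin(-\chi)$ is concave, and $\sin(-\chi)/\psi$ is nonincreasing.

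For the first term, put $X=\pi/2+\chi=(\pi-\psi)/2+\zeta\in(0,\pi/2]$. Then
\[
\frac{\sin\psi\cos\chi}{\psi^2}=2\Big(\frac{\sin(\psi/2)}\psi\Big)^2\cot\tfrac\psi2\,\sin X .
\]
The squared factor is decreasing. The function $X\cot(\psi/2)$ is nonincreasing, because $(\arctan v)/v$ decreases for $v>0$. For $\psi_1<\psi_2$, with corresponding values $X_1,X_2$, it follows that
\[
\frac{\sin X_2}{\sin X_1}\le\max\Big(1,\frac{X_2}{X_1}\Big)\le\frac{\cot(\psi_1/2)}{\cot(\psi_2/2)} .
\]
So $\cot(\psi/2)\sin X$ is nonincreasing too.

\emph{Step 2: $S(\Psi):=\int_0^\Psi\psi^2\sin\varphi\,d\psi$ is positive for $0<\Psi\le\pi$.}
We have
\[
I_0-\Delta_0=(A-1)(1-B)\ge0,\qquad \Delta-\Delta_0=\sin^2\psi\le4\cos^2\tfrac\psi2=I-I_0 .
\]
Thus $\Delta\le I$ and $I_0\le I$. By \eqref{eq:slope}, $d\varphi/dx\le1$. This derivative is also bounded below by a positive constant. So there is a unique $x_*\ge\pi$ at which $\varphi=\pi$. Put $\psi_*=2\gd x_*$. Clearly $S>0$ on $(0,\psi_*]$.

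For $0\le x\le x_*$, the bound on the derivative gives $\varphi\le x\le\varphi+x_*-\pi$. Hence $\gd x\ge\gd\varphi$ and $\sech x\ge e^{\pi-x_*}\sech\varphi$. Using also $dx\ge d\varphi$, we find
\begin{align*}
S(\psi_*)&=8\int_0^{x_*}(\gd x)^2\sech x\,\sin\varphi\,dx
\ \ge\ 8e^{\pi-x_*}\int_1^2(\gd\varphi)^2\sech\varphi\,\sin\varphi\,d\varphi\\
&\ge8e^{\pi-x_*}\,\sin1\cdot\frac{(\gd2)^3-(\gd1)^3}3\ >\ 70\,e^{-x_*}.
\end{align*}
The last step uses $e^\pi>23$, $\sin1>0.8$, $\gd2>1.3$ and $\gd1<0.87$. The rest of the integral is at most
\[
\int_{\psi_*}^\pi\psi^2\,d\psi\le2\pi^2\int_{x_*}^\infty\sech x\,dx\le4\pi^2e^{-x_*}<40\,e^{-x_*}
\]
in absolute value. So $S>0$ on $[\psi_*,\pi]$ as well.

\emph{Step 3: conclusion.} By Step 1, for each $v>0$ the set $\{\psi\in(0,\pi):Q/\psi^2>v\}$ is an interval with endpoints $0$ and $\Psi_v$. It is nonempty for small $v$. Fubini's theorem and Step 2 give
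\[
\int_0^\pi Q\sin\varphi\,d\psi=\int_0^\infty S(\Psi_v)\,dv>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Since $\xi$ is bounded and nonconstant, $a=g+\ddot\xi$ is nonconstant. It is also recurrent, so it is not monotone, and $\dot a$ takes both signs. On an interval where $\dot a\neq0$, the function $a$ has at most one zero. Hence there are closed intervals on which $a\neq0$ and $\dot a$ has either prescribed sign. By periodicity, or by uniform recurrence of linear flows on tori, such intervals recur with bounded gaps and uniform constants. This proves (A4).

Assumptions (A1) and (A2) were checked in Sections \ref{s:conf} and \ref{s:cycle}. For the top, (A3) follows from Lemma \ref{Lm:top}. For the double pendulum, take $\M_++\M_-$ as the analytic function in (c). By Lemma \ref{Lm:dp}, it is positive in case (b), so it is not identically zero. Wherever it is nonzero, at least one of $\M_\pm$ is nonzero, and the corresponding loop satisfies (A3). Theorem \ref{Thm:gen} now gives both assertions.
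\end{proof}

\appendix
\section{Andoyer--Deprit coordinates for the top}\label{app}

Consider the level $|\gamma|=1$, $M\cdot\gamma=0$ of the Euler--Poisson equations. Where $(M_1,M_2)\neq0$, the Andoyer--Deprit variables $(J,\theta)$, $(p,\psi)$ are canonical coordinates on this level; see \cite{AKN}. With $y=p/J\in(-1,1)$, they are given by
\begin{align*}
M&=J\big(\sqrt{1-y^2}\,\sin\psi,\ \sqrt{1-y^2}\,\cos\psi,\ y\big),\\
\gamma&=\cos\theta\,\big(y\sin\psi,\ y\cos\psi,\ -\sqrt{1-y^2}\big)+\sin\theta\,\big(\cos\psi,\ -\sin\psi,\ 0\big).
\end{align*}
The two vectors in the second line form an orthonormal basis of $M^\perp$, and $\partial_\theta\gamma=\gamma\times M/J$. On the separatrices \eqref{eq:septop} we have $|y|\le|\kappa_3|<1$. So these coordinates cover a neighborhood of the whole cycle.

\end{document}
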